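# A short proof of the bilipschitz invariance of analytic capacity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Tolsa proved that analytic capacity and continuous analytic capacity are invariant, up to constants, under bilipschitz maps. The core of his proof is a bound for the Menger curvature of the image of a measure, obtained from a corona decomposition. We prove this bound from scratch, by expanding one square and applying an elementary inequality for triangles. The argument also gives the sharp order of the distortion: an $L$-bilipschitz map changes either capacity by a factor of at most $CL^2$, and the exponent $2$ cannot be lowered.

## 1. Introduction

The *analytic capacity* of a compact set $E\subset\mathbb C$ is $\gamma(E)=\sup|f'(\infty)|$. The supremum is over analytic functions $f$ on $\mathbb C\setminus E$ with $|f|\le1$, and $f'(\infty)=\lim_{z\to\infty}z(f(z)-f(\infty))$. The *continuous analytic capacity* $\alpha(E)$ is defined in the same way, with $f$ also required to be continuous and bounded by $1$ on all of $\mathbb C$.

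The *Menger curvature* $c(x,y,z)$ is the reciprocal of the radius of the circle through $x,y,z$. It is $0$ if the points are collinear or two of them coincide. The curvature of a positive measure $\mu$, introduced by Melnikov [Me], is
$$c^2(\mu)=\iiint c(x,y,z)^2\,d\mu(x)\,d\mu(y)\,d\mu(z).$$

We consider maps $\varphi:E\to\mathbb C$ such that, for some $0<m\le M$,
$$m|x-y|\le|\varphi(x)-\varphi(y)|\le M|x-y|\qquad(x,y\in E).\tag{1}$$
The map is *$L$-bilipschitz* if (1) holds with $m=1/L$ and $M=L$. We write $\varphi_\sharp\mu$ for the image of $\mu$ under $\varphi$.

**Theorem 1.** *Let $E\subset\mathbb C$ be compact, let $\varphi:E\to\mathbb C$ satisfy (1), and let $\kappa$ be either $\gamma$ or $\alpha$. Then, with an absolute constant $C$,*
$$C^{-1}\,m\sqrt{m/M}\;\kappa(E)\le\kappa(\varphi(E))\le C\,M\sqrt{M/m}\;\kappa(E).$$
*In particular, if $\varphi$ is $L$-bilipschitz, then $C^{-1}L^{-2}\kappa(E)\le\kappa(\varphi(E))\le CL^2\kappa(E)$.*

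The main step is the following estimate.

**Theorem 2.** *Let $\mu$ be a finite positive Borel measure on a Borel set $E\subset\mathbb C$, with*
$$\mu(B(x,r))\le\theta r\qquad(x\in E,\ r>0).\tag{2}$$
*If $\varphi:E\to\mathbb C$ satisfies (1), then*
$$c^2(\varphi_\sharp\mu)\le\frac{64M}{m^3}\Bigl(c^2(\mu)+6\theta^2\mu(E)\Bigr).$$

One says that the Cauchy transform is *bounded on $L^2(\mu)$* if the operators
$$\mathcal C_{\mu,\varepsilon}f(x)=\int_{|y-x|>\varepsilon}\frac{f(y)}{y-x}\,d\mu(y)$$
are bounded on $L^2(\mu)$ uniformly in $\varepsilon>0$.

**Theorem 3.** *Let $\mu$ be a Radon measure on $\mathbb C$ without atoms, and let $\varphi$ be a bilipschitz map of $\mathbb C$ onto itself. If the Cauchy transform is bounded on $L^2(\mu)$, then it is bounded on $L^2(\varphi_\sharp\mu)$.*

### Previous results

Verdera [V] asked how analytic capacity behaves under bilipschitz maps, and Garnett and Verdera [GV] proved invariance for a class of Cantor sets. Theorems 1–3, with unspecified constants depending on $\varphi$, are due to Tolsa [T05, Theorems 1.1, 1.3 and 1.4]. Nearly all of that 62-page paper is devoted to the curvature estimate. It builds a corona decomposition for non-doubling measures. It uses Jones' travelling salesman theorem, the David–Léger theorem, and the $L^2$ boundedness of the Cauchy transform on Ahlfors regular curves.

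Azzam and Tolsa [AT] later compared curvature with a square function of Jones' $\beta$-numbers. Chunaev, Mateu and Tolsa [CMT, Section 15] gave an alternative and simpler proof of the bilipschitz invariance, which is the simplest earlier proof I know. It uses the David–Mattila lattice, stopping times, approximating Lipschitz graphs, and a packing estimate for a corona decomposition. See [T26] for a recent survey, including the analogues in higher dimensions.

### What is new

The first contribution is the proof of Theorem 2, given in full in Sections 2 and 3. It uses only elementary integration and trigonometry. There is no decomposition of the measure, no rectifiability theory and no Calderón–Zygmund theory.

The idea is to use the symmetrization method of Melnikov and Verdera [Me, MV] with the sign reversed. That method normally bounds the $L^2$ norm of a singular integral by a nonnegative three-point function. We build from $\varphi$ a kernel whose three-point function is at most
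$$c(x,y,z)^2-\text{const}\cdot c(\varphi(x),\varphi(y),\varphi(z))^2 .$$
Its integral equals a multiple of a squared $L^2$ norm, up to an error $O(\theta^2\mu(E))$. We never estimate that norm. We use only that it is nonnegative.

The second contribution is the explicit dependence on $m$ and $M$, which to my knowledge is new. Section 5 shows that both bounds in Theorem 1 are optimal up to the value of $C$.

### What is quoted

To pass from Theorem 2 to Theorems 1 and 3, we use the same earlier results that [T05] uses for this purpose. They are substantial theorems and we do not reprove them. They concern a single set or measure, involve no mapping, and do not depend on [T05].

For compact $E$, let $\mathcal M_\gamma(E)$ be the set of positive Borel measures $\mu$ supported on $E$ that satisfy (2) with $\theta=1$ and have $c^2(\mu)\le\mu(E)$. Let $\mathcal M_\alpha(E)$ consist of those $\mu\in\mathcal M_\gamma(E)$ for which $\lim_{r\to0}\mu(B(x,r))/r=0$ at every $x\in E$.

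**Theorem A** ([T03] for $\gamma$, [T04] for $\alpha$). *There is an absolute constant $C_0$ such that, for $\kappa\in\{\gamma,\alpha\}$ and every compact $E\subset\mathbb C$,*
$$C_0^{-1}\kappa(E)\le\sup\{\mu(E):\mu\in\mathcal M_\kappa(E)\}\le C_0\,\kappa(E).$$

The next result is needed only for Theorem 3.

**Theorem B** ([T99]; see also [NTV]). *Let $\mu$ be a Radon measure on $\mathbb C$ without atoms. The Cauchy transform is bounded on $L^2(\mu)$ if and only if there is a constant $C$ such that $\mu(B)\le Cr$ and $c^2(\mu|_B)\le C\mu(B)$ for every disc $B=B(x,r)$.*

## 2. Two elementary lemmas

We identify $\mathbb C$ with $\mathbb R^2$ and write $u\cdot v$ for the real inner product. For an $\mathbb R^2$-valued kernel $K$ and distinct points $x,y,z$, put
$$P_K(x,y,z)=K(x,y)\cdot K(x,z)+K(y,z)\cdot K(y,x)+K(z,x)\cdot K(z,y).$$
Let $T_\varepsilon$ be the set of triples in $E^3$ whose three mutual distances all exceed $\varepsilon$, and write $\mu^3=\mu\times\mu\times\mu$.

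The first lemma is the computation of Melnikov and Verdera [MV]; see [CMPT] for its use with other kernels. It requires only a bound on the size of the kernel.

**Lemma 4.** *Let $\mu$ and $E$ be as in Theorem 2. Let $K(x,y)\in\mathbb R^2$ be a Borel kernel with $|K(x,y)|\le1/|x-y|$ for distinct $x,y\in E$. For $\varepsilon>0$ put $K_\varepsilon(x)=\int_{|x-y|>\varepsilon}K(x,y)\,d\mu(y)$. Then*
$$\left|\int_{T_\varepsilon}P_K\,d\mu^3-3\int|K_\varepsilon|^2\,d\mu\right|\le6\theta^2\mu(E).$$
*In particular,*
$$\int_{T_\varepsilon}P_K\,d\mu^3\ge-6\theta^2\mu(E).\tag{3}$$

*Proof.* The truncated kernel is bounded and $\mu$ is finite, so Fubini's theorem gives
$$\int|K_\varepsilon|^2\,d\mu=\Bigl(\int_{T_\varepsilon}+\int_{U_\varepsilon}\Bigr)K(x,y)\cdot K(x,z)\,d\mu^3,$$
where $U_\varepsilon=\{|x-y|>\varepsilon,\ |x-z|>\varepsilon,\ |y-z|\le\varepsilon\}$. The set $T_\varepsilon$ is invariant under permutations, so the first integral equals $\frac13\int_{T_\varepsilon}P_K\,d\mu^3$.

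For the second, note that $|K(x,y)\cdot K(x,z)|\le\frac12\bigl(|x-y|^{-2}+|x-z|^{-2}\bigr)$ and that $U_\varepsilon$ is symmetric in $y$ and $z$. So the second integral is at most, in absolute value,
$$\int_E\mu\bigl(\overline B(y,\varepsilon)\bigr)\int_{|x-y|>\varepsilon}\frac{d\mu(x)}{|x-y|^2}\,d\mu(y).$$
By (2), for $y\in E$ we have $\mu(\overline B(y,\varepsilon))\le\theta\varepsilon$ and
$$\int_{|x-y|>\varepsilon}\frac{d\mu(x)}{|x-y|^2}\le\int_\varepsilon^\infty\frac{2\mu(B(y,r))}{r^3}\,dr\le\frac{2\theta}{\varepsilon}.$$
Hence the second integral is at most $2\theta^2\mu(E)$ in absolute value. ∎

Below, $\{i,j,k\}=\{1,2,3\}$. If $t=(t_1,t_2,t_3)$ satisfies the triangle inequalities $t_i\le t_j+t_k$, its *excess* is
$$\partial(t)=\min_i\,(t_j+t_k-t_i)\ge0.$$
The excess is a familiar companion of Menger curvature in metric spaces; see [H, S].

**Lemma 5.** *Consider a triangle with distinct, possibly collinear, vertices. Let $s=(s_1,s_2,s_3)$ be its side lengths, $\omega_1,\omega_2,\omega_3\in[0,\pi]$ the opposite angles, and $c$ its Menger curvature. Then:*

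*(a) $2\sum_i s_i\cos\omega_i=s_1s_2s_3\,c^2$.*

*(b) $s_1s_2s_3\,c^2\le8\,\partial(s)$.*

*(c) $\sum_i t_i\cos\omega_i\ge\partial(t)$ for every triple $t$ satisfying the triangle inequalities.*

*Proof.* Let $\Delta$ be the area of the triangle. Since $c=4\Delta/(s_1s_2s_3)$, we have $s_1s_2s_3\,c^2=16\Delta^2/(s_1s_2s_3)$.

(a) By the law of cosines and Heron's formula,
$$2\sum_i s_i\cos\omega_i=\frac{\sum_i s_i^2(s_j^2+s_k^2-s_i^2)}{s_1s_2s_3}=\frac{16\Delta^2}{s_1s_2s_3}.$$

(b) Let $s_1$ be the longest side. By Heron's formula and $|s_1-s_2|\le s_3$,
$$16\Delta^2=(s_2+s_3-s_1)\,(s_1+s_3-s_2)\,\bigl((s_1+s_2)^2-s_3^2\bigr)\le\partial(s)\cdot2s_3\cdot4s_1s_2 .$$

(c) Put $e_i=t_j+t_k-t_i$. Then $e_i\ge\partial(t)$ and $t_i=(e_j+e_k)/2$. Since $\omega_j\le\pi-\omega_k$, we have $\cos\omega_j+\cos\omega_k\ge0$. Therefore
$$\sum_i t_i\cos\omega_i=\sum_i e_i\,\frac{\cos\omega_j+\cos\omega_k}{2}\ge\partial(t)\sum_i\cos\omega_i .$$
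Finally, the angles add up to $\pi$, so $\sum_i\cos\omega_i=1+4\prod_i\sin(\omega_i/2)\ge1$. ∎

## 3. Proof of Theorem 2

Replacing $\varphi$ by $\varphi/M$ multiplies $c^2(\varphi_\sharp\mu)$ by $M^2$ and replaces $m$ by $m/M$. So we may assume $M=1$. For distinct $x,y\in E$ define
$$K(x,y)=\frac{1}{2|x-y|-|\varphi(x)-\varphi(y)|}\;\frac{x-y}{|x-y|}.$$
The first denominator lies between $|x-y|$ and $2|x-y|$, so Lemma 4 applies to $K$.

Fix distinct $x,y,z\in E$. Let $s_i$ and $\omega_i$ be the sides and angles of this triangle. Let $t_i$ be the corresponding sides of the triangle $\varphi(x),\varphi(y),\varphi(z)$, so that $ms_i\le t_i\le s_i$. The two unit vectors occurring at the $i$-th vertex have inner product $\cos\omega_i$. Hence
$$P_K(x,y,z)=\sum_i\frac{\cos\omega_i}{(2s_j-t_j)(2s_k-t_k)}=\frac{2\sum_i s_i\cos\omega_i}{D}-\frac{\sum_i t_i\cos\omega_i}{D},$$
where $D=\prod_i(2s_i-t_i)$. Since $s_1s_2s_3\le D\le8s_1s_2s_3$, parts (a) and (c) of Lemma 5 give
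$$P_K(x,y,z)\le c(x,y,z)^2-\frac{\partial(t)}{8s_1s_2s_3}.\tag{4}$$
Now apply part (b) to the image triangle and use $t_1t_2t_3\ge m^3s_1s_2s_3$. Together with (4), this yields
$$\frac{m^3}{64}\,c(\varphi(x),\varphi(y),\varphi(z))^2\le\frac{\partial(t)}{8s_1s_2s_3}\le c(x,y,z)^2-P_K(x,y,z).$$
Integrating over $T_\varepsilon$ and using (3), we get
$$\frac{m^3}{64}\int_{T_\varepsilon}c(\varphi(x),\varphi(y),\varphi(z))^2\,d\mu^3\le c^2(\mu)+6\theta^2\mu(E).$$
As $\varepsilon\downarrow0$, the sets $T_\varepsilon$ increase to the set of all triples of distinct points of $E$. By monotone convergence, the integral on the left tends to $c^2(\varphi_\sharp\mu)$. ∎

**Remark.** The proof uses only the distances between image points, and it never uses the dimension of the source. So Theorem 2 holds, with the same constants, for $E\subset\mathbb R^n$ and $\varphi$ with values in any metric space. There the curvature of three points means that of an isometric triple in the plane.

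## 4. Proofs of Theorems 1 and 3

**Proof of Theorem 1.** Let $\mu\in\mathcal M_\kappa(E)$. The measure $\sigma=\varphi_\sharp\mu$ is supported on the compact set $\varphi(E)$ and has total mass $\mu(E)$. By (1),
$$\sigma(B(\varphi(x),r))\le\mu(B(x,r/m))\le r/m\qquad(x\in E,\ r>0).\tag{5}$$
Theorem 2 with $\theta=1$ gives $c^2(\sigma)\le448\,Mm^{-3}\mu(E)$. Put
$$\lambda=\Bigl(\frac{m^3}{448M}\Bigr)^{1/2}.$$
Since $\lambda\le m$, (5) shows that $\lambda\sigma$ satisfies (2) on $\varphi(E)$ with $\theta=1$. Also
$$c^2(\lambda\sigma)=\lambda^3c^2(\sigma)\le\lambda\mu(E)=(\lambda\sigma)(\varphi(E)).$$
If $\kappa=\alpha$, the first inequality in (5) shows in addition that $\sigma(B(w,r))/r\to0$ as $r\to0$, for every $w\in\varphi(E)$. So in both cases $\lambda\sigma\in\mathcal M_\kappa(\varphi(E))$.

By Theorem A, $\lambda\mu(E)\le C_0\,\kappa(\varphi(E))$. Taking the supremum over $\mu$ and using Theorem A again, we obtain
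$$\lambda\,\kappa(E)\le C_0^2\,\kappa(\varphi(E)).$$
This is the lower bound, with $C=\sqrt{448}\,C_0^2$. The upper bound follows by applying the lower bound to $\varphi^{-1}:\varphi(E)\to E$, which satisfies (1) with constants $1/M$ and $1/m$. ∎

**Proof of Theorem 3.** Let $b=\sup_\varepsilon\|\mathcal C_{\mu,\varepsilon}\|_{L^2(\mu)\to L^2(\mu)}$. By Theorem B, $\mu$ satisfies (2) on $\mathbb C$ for some $\theta$.

Let $S$ be a bounded Borel set. Apply Lemma 4 to $\mu|_S$ and the kernel $K(x,y)=(x-y)/|x-y|^2$, which is the complex conjugate of $1/(x-y)$. Here $|K_\varepsilon|=|\mathcal C_{\mu,\varepsilon}\mathbf 1_S|$, and $P_K=c^2/2$ by Lemma 5(a). Letting $\varepsilon\to0$ gives
$$c^2(\mu|_S)\le(6b^2+12\theta^2)\,\mu(S).$$

Now let $\sigma=\varphi_\sharp\mu$, let $B$ be a disc of radius $r$, and take $S=\varphi^{-1}(B)$. As in (5), $\sigma(B)\le\theta r/m$. Since $\sigma|_B=\varphi_\sharp(\mu|_S)$, Theorem 2 gives
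$$c^2(\sigma|_B)\le64Mm^{-3}(6b^2+18\theta^2)\,\sigma(B).$$
By Theorem B, the Cauchy transform is bounded on $L^2(\sigma)$. ∎

## 5. Sharpness

This section is not needed for Theorems 1–3. The square root in Theorem 1 parallels Murai's bound $C(1+\|h'\|_\infty)^{1/2}$ for the Cauchy integral on the graph of a Lipschitz function $h$ [Mu]. David [D] used the four-corner Cantor set to show that Murai's bound is optimal, and we borrow that idea.

**Proposition 6.** *There is an absolute constant $C$ with the following property. For all $0<m\le M$ there are a bijection $\varphi:\mathbb C\to\mathbb C$ satisfying (1) on $\mathbb C$ and a compact set $E$ with $\alpha(E)>0$ such that*
$$\kappa(\varphi(E))\le C\,m\sqrt{m/M}\;\kappa(E)\qquad\text{for }\kappa=\gamma\text{ and }\kappa=\alpha.$$

Passing to inverse maps shows that the upper bound in Theorem 1 is optimal as well.

*Proof.* Both capacities are homogeneous of degree one under dilations, so only the ratio $M/m$ matters. If $M/m<64$, take $\varphi(z)=mz$ and let $E$ be a closed disc. Otherwise normalize $m=1/2$ and put $N=\lfloor M/32\rfloor\ge1$. It suffices to find $\varphi$ satisfying (1) with constants $1/2$ and $32N$, and a compact set $E$ with
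$$\kappa(E)\ge1/8,\qquad\kappa(\varphi(E))\le CN^{-1/2}.$$

*The Cantor set.* Let $Q_0$ be the closed square with vertices $0$, $(1-2i)/3$, $(3-i)/3$, $(2+i)/3$. Obtain $Q_n$ from $Q_{n-1}$ by replacing each square by its four corner squares of one quarter the side length. Mateu, Tolsa and Verdera [MTV] proved that $\gamma(Q_N)\le CN^{-1/2}$.

The vertices of $Q_0$ have real parts $0,\frac13,1,\frac23$. By induction, the $4^n$ squares of $Q_n$ project onto the $4^n$ intervals $[p4^{-n},(p+1)4^{-n}]\subset[0,1]$ of the real axis, one square onto each. Each square has vertical extent $4^{-n}$. Each also has a diagonal of slope $-1/3$ that projects onto the whole of its interval.

*A Lipschitz graph.* Let
$$F=\Bigl\{u\in[0,1]:\ \operatorname{dist}(u,4^{-n}\mathbb Z)\ge\frac{4^{-n}}{4N}\ \text{ for }n=1,\dots,N\Bigr\}.$$
Each $n$ removes a set of length $1/(2N)$, so $F$ is compact and has length at least $1/2$. The analytic capacity of a compact subset of a line is a quarter of its length [P]. Thus $\gamma(F)\ge1/8$.

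For $u\in F$, define $h(u)$ so that $u+ih(u)$ lies on the diagonal of slope $-1/3$ of the square of $Q_N$ over $u$. This point is in the interior of $Q_N$. We claim that $h$ is $8N$-Lipschitz. If $u,u'\in F$ lie in the same interval of generation $N$, then $|h(u)-h(u')|=|u-u'|/3$. Otherwise let $n\ge1$ be the first generation in which they lie in different intervals. Then $|u-u'|\ge4^{-n}/(2N)$. Both points of the graph lie in one square of $Q_{n-1}$, so $|h(u)-h(u')|\le4^{1-n}$. This proves the claim.

*The map.* Extend $h$ to an $8N$-Lipschitz function on $\mathbb R$ and set
$$\varphi(u+iv)=u+i\bigl(h(u)+16Nv\bigr).$$
This is a $32N$-Lipschitz bijection of $\mathbb C$. For $z=u+iv$ and $z'=u'+iv'$ we always have $|\varphi(z)-\varphi(z')|\ge|u-u'|$. If $|v-v'|\ge|u-u'|$, we also have $|\varphi(z)-\varphi(z')|\ge8N|v-v'|$. Hence $|\varphi(z)-\varphi(z')|\ge|z-z'|/2$.

*The set.* Let $E$ be the closed $\delta$-neighbourhood of $F$ in $\mathbb C$. Since $\varphi(F)$ is a compact subset of the interior of $Q_N$, we can choose $\delta>0$ so that $\varphi(E)\subset Q_N$. Then
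$$\alpha(\varphi(E))\le\gamma(\varphi(E))\le\gamma(Q_N)\le CN^{-1/2}.$$
Finally, let $f$ be analytic off $F$ with $|f|\le1$. Convolve $f$ with a smooth radial probability density supported in $B(0,\delta)$. The result is continuous on $\mathbb C$ and bounded by $1$, and it equals $f$ off $E$ by the mean value property. Therefore $\gamma(E)\ge\alpha(E)\ge\gamma(F)\ge1/8$. ∎
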